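\documentclass[10pt,letterpaper]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.2cm,bottom=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[T2A,OT1]{fontenc}
\DeclareSymbolFont{cyrillic}{T2A}{cmr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrillic}{216}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\PP}{\mathfrak{P}}
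\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Sel}{\mathrm{Sel}_{\mathrm{BK}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Heegner points and horizontal anticyclotomic twists]{Heegner points and horizontal anticyclotomic twists of Hilbert modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a horizontal analogue of Mazur's conjecture on Heegner points over every totally real field $F$, with no Heegner hypothesis. Let $f$ be a non-CM Hilbert newform of parallel weight $2$ and trivial character, and let $K/F$ be a CM extension. For a set of conductors $\fc$ of density one, all but a vanishing proportion of the ring class characters modulo $\fc$ have the following property: if the twist of $f$ has root number $-1$, then its $L$-function has a simple zero at the center. The rank part of the Bloch--Kato conjecture follows for these twists, at every prime.

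The exceptional set is small enough to determine the growth of Mordell--Weil groups. For a non-CM modular elliptic curve $E/F$ with root number $-1$ over $K$, and under the usual coprimality conditions, the rank of $E$ over the ring class field $K[\fc]$ is asymptotic to $[K[\fc]:K]$ for almost all $\fc$. The proof rests on a congruence, valid at split and at inert primes, which removes a prime from the conductor of a character at the cost of changing its infinity type.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F$ be a totally real field, and let $f$ be a Hilbert newform over $F$ of parallel weight $2$, level $\fN$ and trivial central character. Let $K$ be a totally imaginary quadratic extension of $F$, and let $\chi$ be an anticyclotomic Hecke character of $K$. Each finite place of a field of coefficients gives a conjugate self-dual representation $V_{f,\chi}$ of $\Gal(\Qbar/K)$, and the Bloch--Kato conjecture predicts that
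\begin{equation}\label{eq:BK}
\ord_{s=1}L(f/K,\chi,s)=\dim\Sel(K,V_{f,\chi}).
\end{equation}

Suppose $\chi$ has finite order and the root number $\epsilon(f,\chi)$ is $-1$. Then both sides of \eqref{eq:BK} are known to equal $1$ as soon as the Heegner point attached to $\chi$ is nonzero. The question is how often this happens. Mazur's conjecture, now a theorem of Cornut and Vatsal, concerns the characters whose conductor is a power of one fixed prime, and these have density zero. In this paper the conductor runs over all ideals. We show that the Heegner point is almost always nonzero, and we deduce an asymptotic formula for Mordell--Weil ranks over ring class fields.

\subsection{Main results}

Fix embeddings $K\subset\Qbar\subset\bC$, and let $\tau$ be the resulting real place of $F$. For a nonzero ideal $\fc\subset\cO_F$ put $\cO_\fc=\cO_F+\fc\cO_K$. Let $K[\fc]$ be the abelian extension of $K$ with Galois group
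\[
\mathcal{G}_\fc=\widehat K^\times/K^\times\widehat F^\times\widehat{\cO}_\fc^\times,
\]
and put $h(\fc)=[K[\fc]:K]$. For $F=\Q$ this is the usual ring class field. A statement holds for \emph{almost all} $\fc$ if the exceptions have natural density zero. Our only standing hypothesis is that
\begin{equation}\label{eq:ncm}
\textrm{$f$ does not have complex multiplication.}\tag{ncm}
\end{equation}

\subsubsection{The Bloch--Kato conjecture in rank $1$}

\begin{mainthm}[Theorem~\ref{thm:BK}]\label{thmA}
Assume \eqref{eq:ncm} and let $0<\theta<1$. For almost all $\fc$, the equalities
\[
\ord_{s=1}L(f/K,\chi,s)=\dim\Sel(K,V_{f,\chi})=1
\]
hold, at every finite place of the coefficient field, for all characters $\chi$ of $\mathcal{G}_\fc$ with $\epsilon(f,\chi)=-1$, with at most
\[
h(\fc)\exp\bigl(-(\log\Nm\fc)^\theta\bigr)
\]
exceptions.
\end{mainthm}

Nothing is assumed about the decomposition of $\fN$ in $K$, and the ramification of $f$, $K$ and $\chi$ may overlap. Order all ring class characters by the norm of their conductor. It follows that those with root number $-1$ and $L'(f/K,\chi,1)=0$ have density zero.

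\subsubsection{Mordell--Weil ranks over ring class fields}

Suppose now that $f$ is attached to an elliptic curve $E/F$, and that
\begin{equation}\label{eq:ind}
\textrm{$\fN$ is prime to the discriminant of $K/F$, and $\epsilon(E/K)=-1$.}\tag{ind}
\end{equation}
Then every ring class character of conductor prime to $\fN$ has root number $-1$. Write $K_\chi$ for the cyclic extension of $K$ cut out by $\chi$.

\begin{mainthm}[Theorem~\ref{thm:MW}]\label{thmB}
Assume \eqref{eq:ncm} and \eqref{eq:ind}, and let $0<\theta<1$. For almost all $\fc$ prime to $\fN$,
\[
\bigl|\rank_\Z E(K[\fc])-h(\fc)\bigr|\leq h(\fc)\exp\bigl(-(\log\Nm\fc)^\theta\bigr).
\]
The same quantity bounds the number of characters $\chi$ of $\mathcal{G}_\fc$ for which one of the following fails: $L(E/K,\chi,s)$ has a simple zero at $s=1$; the $\chi$-part of $E(K[\fc])\otimes\bC$ is a line spanned by a Heegner point; the $\chi$-part of $\Sha(E/K_\chi)$ is finite.
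\end{mainthm}

A density one statement would not suffice for the rank formula, since descent allows each exceptional character to contribute about $\log\Nm\fc$ to the rank. This is the reason for the error term in Theorem~\ref{thmA}.

\subsubsection{The congruence}

Say that $\chi$ has \emph{weight} $j$ if its infinity type is $(-j,j)$ at $\tau$ and trivial elsewhere. To such characters we attach periods $P(\chi)$ on a Shimura curve. For $j=0$ the period is a Heegner point. For $j\neq0$ the root number is $+1$, and the period is an algebraic number. The following result holds for every sufficiently large prime $\pp$ of $F$ of degree one, whether it is split or inert in $K$.

\begin{mainthm}[Theorem~\ref{thm:cong}]\label{thmC}
Let $\PP$ be a prime of $\Qbar$ above $\pp$. Let $\chi$ be tamely ramified at $\pp$, and let $\chi'$ be obtained from $\chi$ by trading this ramification for a change of weight, so that $\chi'\equiv\chi$ modulo $\PP$. Under the conditions on the weights and conductors stated in \S\ref{subsec:cong},
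\[
P(\chi)=0\quad\Longrightarrow\quad P(\chi')\equiv0\pmod{\PP}.
\]
\end{mainthm}

The number $P(\chi')$ does not depend on $\pp$ and has small height. If it is nonzero, it is therefore a unit at most of the primes one could have started from (Proposition~\ref{prop:count}). Thus, for a typical $\chi$, vanishing persists as the large primes are removed from the conductor one at a time. The process stops at a gap in the factorization of $\fc$. There a multiplicity estimate supplies a nonzero period of polynomially bounded weight (Theorem~\ref{thm:seed}), and the freedom in the choice of the primes $\PP$ lets us arrive at exactly this weight. The same argument gives the analogue of Theorem~\ref{thmA} for the central values $L(f/K,\chi,1)$ in any fixed weight $j\neq0$; see Theorem~\ref{thm:BK}.

\subsection{Relation to previous works}

Mazur's conjecture \cite{Maz} was proved by Cornut \cite{Cor} and Vatsal \cite{Vat}, and extended by them to totally real fields \cite{CV07}. For varying conductors, Nekov\'a\v{r}--Schappacher \cite{NS} showed that classical Heegner points of large conductor have infinite order. For class group characters of a varying field $K$, Michel--Venkatesh \cite{MV} and Templier \cite{Tem} obtained quantitative nonvanishing results over $\Q$, with a number of twists that is a small power of the discriminant. Over totally real fields, Burungale--Tian \cite{BT} proved that the number of such twists with a simple zero tends to infinity. For Dirichlet twists of an elliptic curve over $\Q$, a density one theorem in prime conductor is due to Chinta \cite{Chi}, who averages $L$-values over Galois orbits. No moments of $L$-functions are computed here.

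Our starting point is the paper of Castella--Do \cite{CD}. They divide the anticyclotomic twists of an elliptic newform into four regions according to root number and infinity type, link adjacent regions by $p$-adic variation for a fixed split prime $p$, and point to totally real fields as the next case. We cross one of the same walls, but with a prime $p$ that divides the conductor and moves with it.

At split primes, Theorem~\ref{thmC} is in substance the reduction modulo $p$ of the formula of Bertolini--Darmon--Prasanna \cite{BDP}, as extended by Castella--Hsieh \cite{CH} and Liu--Zhang--Zhang \cite{LZZ}. At inert primes it uses the geometry of the quasi-canonical liftings of Gross \cite{Gro}; for $p$-adic $L$-functions at such primes over $\Q$, see Andreatta--Iovita \cite{AI}. We give one direct proof for both cases. The use of Ratner's theorems to separate incommensurable translates of an automorphic form is an idea of Vatsal and Cornut. We apply it at the real place, and combine it with a zero estimate of Gabrielov \cite{Gab}.

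We prove nothing about finite order characters of root number $+1$, or about derivatives in higher weight. In particular the definite case of \cite{CD} is not reached. Nor do we obtain a statement for every $\fc$.

\part{The periods}

\section{Preliminaries}

\subsection{Anticyclotomic characters}

\subsubsection{Weights and conductors}

Let $T$ be the torus over $F$ with $T(F)=K^\times/F^\times$. Write $T_v=T(F_v)$, let $\hT$ be the group of finite adelic points, and let $T^\circ=\prod_vT_v^\circ$ be its maximal compact subgroup. The group $\hT/T^\circ$ is torsion-free, and $T(F)$ is discrete and cocompact in $\hT$. Put $h_0=[\hT:T(F)T^\circ]$. Let
\[
\rho:T(F)\hookrightarrow K^\times\subset\Qbar^\times,\qquad\rho(\alpha)=\alpha/\bar\alpha.
\]
A \emph{character of weight $j\in\Z$} is a locally constant homomorphism $\chi:\hT\to\Qbar^\times$ whose restriction to $T(F)$ is $\rho^j$. We fix one character $\psi$ of weight $1$. Its values lie in a number field and have complex absolute value $1$.

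Let $\eta$ be the quadratic character of $K/F$. Let $S$ be the set of primes dividing $2\fN$ or ramified in $K$. For $v\notin S$ and $e\geq0$, let $T_v^{(e)}\subset T_v^\circ$ be the image of $(\cO_{F_v}+v^e\cO_{K_v})^\times$. For $\fc=\prod v^{e_v}$ prime to $S$ put
\[
m(\fc)=\prod_{v\mid\fc}[T_v^\circ:T_v^{(e_v)}]=\prod_{v\mid\fc}\Nm v^{e_v-1}(\Nm v-\eta(v)).
\]
The group $T_v^\circ/T_v^{(1)}$ is cyclic.

\subsubsection{Root numbers}\label{subsubsec:root}

Let $\Sigma(\chi)$ be the set of finite places $v$ at which the local representation attached to $f$ has no nonzero $(T_v,\chi_v)$-equivariant functional. By the theorem of Tunnell and Saito (see \cite[Ch.~1]{YZZ}), $\Sigma(\chi)$ consists of nonsplit primes dividing $\fN$, and at these primes such a functional exists on the Jacquet--Langlands transfer. Moreover
\[
\epsilon(f,\chi)=\begin{cases}(-1)^{\#\Sigma(\chi)+[F:\Q]}&\textrm{if $j=0$,}\\ -(-1)^{\#\Sigma(\chi)+[F:\Q]}&\textrm{if $j\neq0$.}\end{cases}
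\]
The set $\Sigma(\chi)$ depends only on the restriction $\xi_S$ of $\chi$ to $T_S^\circ=\prod_{v\in S}T_v^\circ$. We call $\xi_S$ \emph{indefinite} if $\#\Sigma+[F:\Q]$ is odd.

Until \S\ref{sec:arith} we fix an indefinite $\xi_S$, and all ideals $\fc$ are prime to $S$. Let $\fX_j(\fc)$ be the set of characters of weight $j$ that restrict to $\xi_S$ and are trivial on $T_v^{(e_v)}$ for all $v\notin S$. It has at most $h_0m(\fc)$ elements. The \emph{conductor} of $\chi$ will mean the smallest such $\fc$ for divisibility. Implied constants may depend on $f$, $K$, $\xi_S$ and the auxiliary choices of this section, but not on $\fc$, $\pp$, $\chi$ or its weight.

\subsection{Shimura curves and CM periods}

\subsubsection{The curve}

Our references are \cite[Ch.~3]{YZZ} and \cite{LZZ}. Let $B/F$ be the quaternion algebra ramified at $\Sigma$ and at the real places other than $\tau$. Embed $K$ in $B$, put $G=B^\times/F^\times\supset T$, and let $\hG$ be its group of finite adelic points. For $U\subset\hG$ compact open, let $\Sh_U/F$ be the compactified Shimura curve. The group $\hG$ acts on $\Sh=\varprojlim\Sh_U$ on the right, over $F$, and on differentials by pullback.

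The noncuspidal points of $\Sh$ fixed by $T(F)$ form two orbits $x^+\hT$ and $x^-\hT$. An element $\gamma\in T(F)$ acts on the cotangent spaces along $x^\pm\hT$ by $\rho(\gamma)^{\pm1}$. The stabilizer of $x^\pm$ in $\hG$ is $T(F)$.

Let $\pi\subset\varinjlim H^0(\Sh_{U,\Qbar},\Omega^1)$ be the representation of $\hG$ attached to $f$. Let $A/F$ be the corresponding simple abelian variety, with its action of the Hecke field $\Q_f\subset\Qbar$. Let $\omega_A$ be a nonzero invariant differential on which $\Q_f$ acts through this embedding. Then $\pi$ is spanned by the forms $\phi^*\omega_A$, where $\phi:\Sh_U\to A$ runs over the morphisms normalized by the Hodge class.

Choose a maximal order of $B$ containing $\cO_K$. For $v\notin S$ let $U_v$ be the image of its local unit group. By \S\ref{subsubsec:root} we can choose $U=U_S\prod_{v\notin S}U_v$ and $\phi:\Sh_U\to A$ such that
\[
\varphi^\circ=\phi^*\omega_A
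\]
has nonzero $\xi_S$-component under $T_S^\circ$. We take $U_S$ so small that $U$ is neat and the components of $\Sh_U$ have genus at least $2$. Put $V_S=U_S\cap\ker\xi_S$.

For $v\notin S$ identify $B_v$ with $\mathrm{End}_{F_v}(K_v)$, so that $U_v$ fixes the class of the lattice $\cO_{K_v}$. Let $g_{v,e}$ carry this lattice to $\cO_{F_v}+v^e\cO_{K_v}$, with $g_{v,0}=1$. For $\fc=\prod v^{e_v}$ put $g_\fc=\prod g_{v,e_v}$. We shall use the following remark, which follows by taking principal congruence subgroups at the primes dividing $\fc$:
\begin{equation}\label{eq:level}
\parbox{0.84\textwidth}{for a fixed compact set $\Omega\subset\hT$, there is an open normal subgroup $U'\subset U$ of index $O(\Nm\fc^3)$ contained in $tg_\ff U(tg_\ff)^{-1}$ for all $t\in\Omega$ and $\ff\mid\fc$.}
\end{equation}

\subsubsection{Canonical coordinates}

Let $u=u_\pm$ be a rational function on $\Sh_{U,\Qbar}$ which is a local parameter at the image of $x^\pm$. It is also a formal parameter at $x^\pm$. Uniformize the component through $x^\pm$ by a disc centered at this point, and let $w=w_\pm$ be the linear coordinate on the disc, scaled so that $w=u+O(u^2)$. Then
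\[
\gamma^*w_\pm=\rho(\gamma)^{\pm1}w_\pm\qquad(\gamma\in T(F)).
\]
For one $\gamma$ of infinite order, this equation determines the coefficients of $w$ recursively from those of the algebraic function $\gamma^*u$. Hence they lie in a number field.

Fix a number field $K_0$ containing $K$, $\Q_f$ and the values of $\psi$ and $\xi_S$. We take it so large that $\omega_A$, $u_\pm$, $w_\pm$ and the images of $x^\pm$ in $\Sh_U$ are defined over it.

\begin{lem}\label{lem:ode}
There are $y_1=u,y_2,\dots,y_n\in K_0[[w]]$ with the following properties.
\begin{enumerate}
\item Each $dy_i/dw$ is a polynomial over $K_0$ in $y_1,\dots,y_n$.
\item Every section of $\Omega^1(\mathrm{cusps})^{\otimes k}$ on $\Sh_{U,\bC}$ expands as $dw^k$ times a polynomial of degree $O(k)$ in $y_1,\dots,y_n$.
\end{enumerate}
\end{lem}

\begin{proof}
The Schwarzian derivative $\{w;u\}$ is a rational function on the component of $\Sh_U$ under consideration, and it is defined over $K_0$ because its expansion is. Let $R_0$ be the coordinate ring of an affine neighborhood of the image of $x^\pm$. Choose the neighborhood without cusps, with $u$ and $\{w;u\}$ regular and $du$ nowhere zero on it. Write $u'=du/dw$. The identity
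\[
u'''=\tfrac32\,u''^2/u'-u'^3\{w;u\}
\]
shows that $R_0[u',1/u',u'']$ is stable under $d/dw$. Take for the $y_i$ a set of generators of this algebra. Part (2) holds because the graded ring of sections of $\Omega^1(\mathrm{cusps})$ is finitely generated.
\end{proof}

\subsubsection{The periods}

For $\varphi\in\pi$ define numbers $\ell_j(\varphi)\in\Qbar$, for $j\neq0$, by the expansions
\[
\varphi=\sum_{n\geq1}\ell_{\pm n}(\varphi)\,w_\pm^{n-1}dw_\pm\qquad\textrm{at $x^\pm$.}
\]
Let $\ell_0:\pi\to A(\Qbar)_\Q\otimes_{\Q_f}\Qbar$ be the linear map with $\ell_0(\phi^*\omega_A)=\phi(x^+)$ for all $\phi$. In all cases $\ell_j(\gamma\varphi)=\rho(\gamma)^j\ell_j(\varphi)$ for $\gamma\in T(F)$.

\begin{defn}
For $\chi\in\fX_j(\fc)$ of conductor $\ff$, put
\[
P(\chi)=\int_{T(F)\backslash\hT}\chi(t)^{-1}\ell_j(tg_\ff\varphi^\circ)\,dt,
\]
where $dt$ has total mass $1$. The integral is a finite average.
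\end{defn}

\begin{thm}\label{thm:known}
Suppose that $P(\chi)\neq0$.
\begin{enumerate}
\item If $j\neq0$, then $L(f/K,\chi,1)\neq0$.
\item If $j=0$, then $L'(f/K,\chi,1)\neq0$. Moreover the $\chi$-part of $A(K_\chi)_\Q\otimes_{\Q_f}\Qbar$ is a line spanned by a Heegner point, and the $\chi$-part of $\Sha(A/K_\chi)$ is finite.
\end{enumerate}
\end{thm}

\begin{proof}
Up to a nonzero constant, $\ell_j$ is the value at $x^\pm$ of the $(|j|-1)$-st Shimura--Maass derivative. So $P(\chi)$ is a toric period, and (1) is Waldspurger's theorem \cite{Wal}. For $j=0$, Shimura's reciprocity law identifies $P(\chi)$ with the $\chi^{\pm1}$-component of the point $\phi(x^+g_\ff)$; complex conjugation interchanges the $\chi$- and $\chi^{-1}$-parts. The first claim of (2) follows from the Gross--Zagier formula of \cite[Thm.~1.2]{YZZ} and the definiteness of the N\'eron--Tate height. The rest is the main theorem of \cite{Nek}, whose hypothesis on complex multiplication follows from \eqref{eq:ncm}.
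\end{proof}

\subsection{Reduction at large primes}

Call a prime $\pp$ of $F$ \emph{large} if it has degree one and $p=\Nm\pp$ exceeds a constant chosen so that the following hold:
\begin{itemize}
\item $p>\#\mu(K)+3$, and $p$ is unramified in $K_0$;
\item $p$ is prime to $S$, to the primes where $\psi$ ramifies, to $h_0[T_S^\circ:V_S]$, and to the order of $\psi|_{T^\circ}$;
\item $\Sh_U$ and $A$ have good reduction above $p$, and $\phi$ and $\omega_A$ extend to the smooth models;
\item the images of $x^\pm$ have noncuspidal reduction above $p$, and $u_\pm$ are coordinates on their residue discs.
\end{itemize}
A large prime is \emph{good for $\fc$} if $p\nmid\Nm\fc\cdot m(\fc)$.

Let $\pp$ be large, put $m=m(\pp)=p-\eta(\pp)$, and let $\PP$ be a prime of $\Qbar$ above $\pp$. We use $\PP$ to embed $\Qbar$ in $\bC_p$. Let $\mathfrak{o}\supset\mathfrak{m}$ be the ring of integers of $\bC_p$ and its maximal ideal, and put $W=W(\overline{\mathbf F}_p)\subset\mathfrak o$. A superscript $\pp$ means that the component at $\pp$ is omitted.

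\subsubsection{Teichm\"uller characters}

Extend $\rho$ continuously to $\rho_\PP:T_\pp\to\bC_p^\times$. The character $t\mapsto\psi(t)\rho_\PP(t_\pp)^{-1}$ of the compact group $T(F)\backslash\hT$ takes values in $\mathfrak o^\times$. Let $\omega_\PP$ be the Teichm\"uller lift of its reduction. It is the unique character of weight $0$ and order prime to $p$ that is congruent to $\psi$ on $\hT^\pp$. Put
\[
\lambda_\PP=\psi\,\omega_\PP^{-1}.
\]
This character has weight $1$ and is congruent to $1$ on $\hT^\pp$. It is trivial on $T_v^\circ$ for $v\neq\pp$, since its restriction to that group has order prime to $p$. On $T_\pp^\circ$ it induces a faithful character of $T_\pp^\circ/T_\pp^{(1)}$.

If $\pp$ is good for $\fc$ and $\chi\in\fX_j(\fc\pp)$, then $\chi\psi^{-j}$ has order prime to $p$. Hence $\chi(\hT^\pp)\subset W^\times$.

\subsubsection{Integral models}\label{subsubsec:models}

Put $g=g_{\pp,1}$, and remove the cusps. We use the following facts, from \cite{Car}, \cite{Jar} and \cite[\S3]{CV05}, and from \cite{DR} and \cite{Buz} when $F=\Q$.
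\begin{enumerate}
\item[(M1)] The curve $\Sh/U_\pp$ has a model $\sS$ over $\Z_p$, with an action of $\hG^\pp$, which is pro-\'etale over the smooth model of $\Sh_U$. The image of $x^\pm$ has supersingular reduction exactly when $\pp$ is inert.
\item[(M2)] The curve $\Sh/(U_\pp\cap gU_\pp g^{-1})$ has a regular model $\sS_0(\pp)$. The maps $x\mapsto x$ and $x\mapsto xg$ extend to finite flat $\hG^\pp$-equivariant maps $\alpha,\beta:\sS_0(\pp)\to\sS$.
\item[(M3)] The special fiber of $\sS_0(\pp)$ consists of two copies of that of $\sS$, which cross transversally at the supersingular points. On them $(\alpha,\beta)$ equals $(\Fr,1)$ and $(1,\Fr)$ respectively.
\end{enumerate}
The references treat the group $B^\times$. Passing to $G$ means dividing by the center. At one fixed finite level this is an \'etale quotient for all sufficiently large $p$, so the completed local rings are unchanged. We include this condition in the meaning of ``large''.

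By weak approximation choose $\gamma\in T(F)$ such that $\gamma_\pp$ lies in $T_\pp^\circ$ and generates $T_\pp^\circ/T_\pp^{(1)}$. It acts on $\sS$ through $\gamma^\pp$. Let $\zeta\in W$ be the Teichm\"uller lift of $\rho(\gamma)$, a primitive $m$-th root of unity. Since $m>\#\mu(K)$, the number $\rho(\gamma)$ itself is not a root of unity.

\begin{lem}\label{lem:coord}
The image of $x^\pm$ is a point $y^\pm\in\sS(W)$ fixed by $\gamma$.
\begin{enumerate}
\item On the residue disc of $y^\pm$, the automorphisms $\gamma^{p^{2\nu}}$ converge as $\nu\to\infty$ to an automorphism $\gamma_\infty$. There is a coordinate $z$ over $W$, vanishing at $y^\pm$, with $\gamma_\infty^*z=\zeta^{\pm1}z$.
\item Every such coordinate satisfies $w_\pm=cz+O(z^{m+1})$ with $c\in W^\times$.
\item If $\pp$ is good for $\fc$ and $0<|j|<p$, then $P(\chi)\in W$ for all $\chi\in\fX_j(\fc)$.
\end{enumerate}
\end{lem}

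\begin{proof}
The image of $x^\pm$ in $\Sh_U$ is a $W$-point, so the first assertion follows from (M1). Write the completed local ring as $W[[z]]$ with $z(y^\pm)=0$. Then $\gamma^m$ acts trivially on the graded ring of the ideal $(p,z)$, so it has $p$-power order modulo each power of this ideal. As $p^2\equiv1\pmod m$, the limit $\gamma_\infty$ exists and $\gamma_\infty^m=1$. Projecting $z$ to the $\zeta^{\pm1}$-eigenspace of $\gamma_\infty$ gives (1).

Since $\gamma$ commutes with $\gamma_\infty$, we have $\gamma^*z=\rho(\gamma)^{\pm1}z+O(z^{m+1})$. If $z=\sum c_kw_\pm^k$, this gives $c_k(\rho(\gamma)^{\pm k}-\rho(\gamma)^{\pm1})=0$ for $k\leq m$. So $c_k=0$ for $2\leq k\leq m$. Also $c_1$ is a unit, because $u_\pm$ is a coordinate on the disc. This proves (2).

For (3), put $V=V_S\prod_{v\notin S,\,v\neq\pp}T_v^{(e_v)}$, where $\fc=\prod v^{e_v}$. Choose representatives $t_1,\dots,t_n\in\hT^\pp$ for $\hT/T(F)T_\pp^\circ V$. Their number divides $h_0[T_S^\circ:V_S]m(\fc)$, so it is prime to $p$. We have
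\begin{equation}\label{eq:finite}
P(\chi)=\frac1n\sum_{k=1}^n\chi(t_k)^{-1}\ell_j(t_kg_\ff\varphi^\circ).
\end{equation}
By (M1), all $\hG^\pp$-translates of $\varphi^\circ$ lie in $W[[z]]dz$. Since $|j|\leq m$, part (2) shows that each term is in $W$.
\end{proof}

\section{Main theorems}

In this section we prove three facts about the periods. They satisfy a congruence that removes a prime from the conductor, they have few prime divisors, and they cannot vanish for a long initial range of weights.

\subsection{Removing a prime from the conductor}\label{subsec:cong}

We use the convention $\sgn(0)=+$.

\begin{defn}\label{def:adm}
A pair of integers $(j,j')$ is \emph{admissible for $\pp$} if:
\begin{enumerate}
\item $j'\neq0$ and $\sgn(j')=\eta(\pp)\sgn(j)$;
\item $|j|+|j'|\leq p-2$;
\item $|j'|\geq|j|+2$ when $\pp$ is split or $j=0$.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:cong}
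Let $\pp$ be good for $\fc$, let $\PP\mid\pp$, and let $(j,j')$ be admissible for $\pp$. Suppose that $\chi\in\fX_j(\fc\pp)$ and $\chi'\in\fX_{j'}(\fc)$ satisfy $\chi'=\chi\lambda_\PP^{j'-j}$. If $P(\chi)=0$, then $P(\chi')\in pW$.
\end{thm}

\begin{proof}
Write $\eta=\eta(\pp)$, $\iota=\sgn(j)$ and $\iota'=\eta\iota=\sgn(j')$. Let $\ff$ be the conductor of $\chi'$ and put $\varphi'=g_\ff\varphi^\circ$. Since $0<|j'-j|<m$, the conductor of $\chi$ is $\ff\pp$. So $P(\chi)$ is formed with the vector $g\varphi'$.

\emph{Step 1: two residue discs.} Put $y_0=y^\iota$, and let $z_0$ be a coordinate at $y_0$ as in Lemma~\ref{lem:coord}. Let $\sigma\in\Gal(\Qbar/F)$ be an arithmetic Frobenius element at $\PP$. Let $y_1$ and $z_1$ be the conjugates of $y_0$ and $z_0$ under $\sigma^{-1}$. Then $\Fr$ maps the reduction of $y_1$ to that of $y_0$, and $\Fr^*z_0=z_1^p$ on the special fiber.

The Hecke action is defined over $F$, and $\sigma^{-1}\circ\rho=\rho^\eta$. Hence $\sigma^{-1}x^\iota\in x^{\iota'}\hT$. By weak approximation,
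\[
y_1=y^{\iota'}t_0\quad\textrm{for some $t_0\in\hT^\pp$,}\qquad\textrm{and}\qquad\gamma_\infty^*z_1=\zeta^{\iota'}z_1.
\]
For $\Phi\in\pi^{U_\pp}$ write $\Phi=\sum_{e\geq1}f_e(\Phi)z_1^{e-1}dz_1$ at $y_1$. Lemma~\ref{lem:coord}(2), applied to $t_0^*z_1$, gives a unit $c'\in W^\times$ with
\begin{equation}\label{eq:fe}
f_e(\Phi)=c'^{\,e}\,\ell_{\iota'e}(t_0\Phi)\qquad(1\leq e\leq m).
\end{equation}

\emph{Step 2: the Hecke correspondence.} Let $\tilde y$ be the image of $x^\iota$ in $\sS_0(\pp)$, so that $\alpha(\tilde y)=y_0$. We claim that $\beta(\tilde y)$ lies in the residue disc of $y_1$, and that $\varpi=z_1(\beta(\tilde y))$ satisfies $0<|\varpi|^m\leq|p|$. We also claim that the formal germ of the correspondence at $\tilde y$ is given by
\begin{equation}\label{eq:germ}
z_0=\varpi^ps,\qquad z_1=\varpi\,\Theta(s),\qquad\Theta\in1+s\,\mathfrak o[[s]],\qquad\Theta\equiv(1-s)^\eta\pmod{(\mathfrak m,s^p)}.
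\end{equation}

Suppose $\pp$ is split. By (M1) and (M3), two points of the special fiber lie above the reduction of $y_0$, and both are fixed by $\gamma^\pp$. At one of them $\alpha$ is \'etale, so its only lift above $y_0$ is fixed by $\gamma^\pp$. The orbit of $\tilde y$ under $\gamma^\pp$ has $m$ elements. Thus $\tilde y$ reduces to the other point, where $(\alpha,\beta)=(\Fr,1)$.

The completed local ring at that point is $W[[z_1]]$, and $z_0\equiv z_1^p$ modulo $p$. Equivariance under $\gamma_\infty$ gives $z_0=z_1H(z_1^m)$, with $H\in W[[Z]]$ and $H\equiv Z$ modulo $p$. As $\tilde y$ is not fixed, $\varpi\neq0$. Hence $H(\varpi^m)=0$, which gives $|\varpi|^m\leq|p|$ and $H=(Z-\varpi^m)H_1$ with $H_1\equiv1$ modulo $\mathfrak m$. In the variables of \eqref{eq:germ} the correspondence is $s=\Theta(\Theta^m-1)H_1(\varpi^m\Theta^m)$, with reduction
\[
s=\Theta^p-\Theta.
\]

Suppose $\pp$ is inert. By (M1)--(M3), the completed local ring at the reduction of $\tilde y$ is
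\[
W[[z_0,z_1]]\big/\bigl((z_0-z_1^p)(z_1-H(z_0))-p\,H_1(z_0,z_1)\bigr),
\]
with $H\in z_0^pW[[z_0]]$. Regularity forces $H_1$ to be a unit. At $\tilde y$ we get $\varpi^{p+1}=-pH_1(0,\varpi)$, so $|\varpi|^m=|p|$. Substitute the variables of \eqref{eq:germ} and divide by $\varpi^{p+1}$. The result is an equation over $\mathfrak o$ with reduction
\[
(s-\Theta^p)\Theta+1=0.
\]

In both cases the equation holds at $(s,\Theta)=(0,1)$, and its derivative in $\Theta$ is a unit there. So it has a unique solution $\Theta\in1+s\,\mathfrak o[[s]]$. Since $\Theta^p\equiv1$ modulo $(\mathfrak m,s^p)$, the two reduced equations give \eqref{eq:germ}.

\emph{Step 3: the functional $\Phi\mapsto\ell_j(g\Phi)$.} Note that $g\Phi=\beta^*\Phi$. Suppose $j\neq0$. By \eqref{eq:germ} and Lemma~\ref{lem:coord}(2),
\begin{equation}\label{eq:series}
(c\varpi^p)^{|j|}\,\ell_j(g\Phi)=\sum_{e\geq1}b_e\varpi^ef_e(\Phi),
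\end{equation}
where $b_e\in\mathfrak o$ is the coefficient of $s^{|j|-1}$ in $\Theta^{e-1}\,d\Theta/ds$. Thus
\[
b_e\equiv\pm\binom{\eta e-1}{|j|-1}\pmod{\mathfrak m}.
\]
Put $e_0=|j'|$. For $e=e_0$ the binomial coefficient is, up to sign, $\binom{e_0-1}{|j|-1}$ in the split case and $\binom{e_0+|j|-1}{|j|-1}$ in the inert case. By admissibility it is a unit.

Suppose $j=0$, and apply the $p$-adic logarithm $\log_{\omega_A}$ of $A$. On a residue disc, its pullback by a modular parametrization is a primitive of the pullback of $\omega_A$, given by a convergent power series. Therefore
\begin{equation}\label{eq:series0}
\log_{\omega_A}\ell_0(g\Phi)=\Lambda(\Phi)+\sum_{e\geq1}b_e\varpi^ef_e(\Phi),\qquad b_e=1/e.
\end{equation}
Here $\Lambda(\Phi)$ is the value of the primitive at $y_1$, so that $\Lambda(\gamma^\pp\Phi)=\Lambda(\Phi)$.

In all cases $b_e\varpi^e\to0$, and
\begin{equation}\label{eq:dom}
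|b_e\varpi^e|<|b_{e_0}\varpi^{e_0}|\qquad\textrm{for $e=e_0+rm$ with $r\geq1$.}
\end{equation}
This is clear if $j\neq0$. For $j=0$ it suffices to check that $\ord_p(e)<r$. If $r=1$, then $p<e<2p$ because $2\leq e_0\leq p-2$. If $r\geq2$, then $e\leq(r+1)(p+1)<p^r$.

\emph{Step 4: projection to $\chi$.} With $t_1,\dots,t_n$ as in \eqref{eq:finite}, take
\[
\Phi=\frac1n\sum_{k=1}^n\chi(t_k)^{-1}t_k\varphi'.
\]
All $f_e(\Phi)$ lie in $W$. The elements $(\gamma^\pp)^it_k$, for $0\leq i<m$, cover $\hT/T(F)T_\pp^{(1)}V$ evenly. Hence
\[
P(\chi)=\frac1m\sum_{i=0}^{m-1}\chi(\gamma^\pp)^{-i}\,\ell_j\bigl(g(\gamma^\pp)^i\Phi\bigr).
\]
The same formula holds with $\gamma^{p^{2\nu}}$ in place of $\gamma$. We have
\[
\chi(\gamma^\pp)\equiv\chi'(\gamma^\pp)=\rho(\gamma)^{j'}\pmod p,
\]
so $\chi(\gamma^\pp)^{p^{2\nu}}$ tends to $\zeta^{j'}$. The series in \eqref{eq:series} and \eqref{eq:series0} are continuous functionals on $W[[z_1]]dz_1$ for the $(p,z_1)$-adic topology. We may therefore let $\nu\to\infty$. The average over $i$ becomes the projection to the $\zeta^{j'}$-eigenspace of $\gamma_\infty$. It kills the term $\Lambda$, since $\zeta^{j'}\neq1$, and it keeps exactly the terms with $e\equiv e_0\pmod m$. So $P(\chi)=0$ implies
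\[
\sum_{r\geq0}b_{e_0+rm}\,\varpi^{e_0+rm}f_{e_0+rm}(\Phi)=0.
\]
By \eqref{eq:dom}, $f_{e_0}(\Phi)$ is not a unit, so it lies in $pW$.

Finally, $\chi(t_k)\equiv\chi'(t_k)$ modulo $p$. By \eqref{eq:fe}, and by \eqref{eq:finite} for the representatives $t_0t_k$,
\[
f_{e_0}(\Phi)\equiv\frac{c'^{\,e_0}}{n}\sum_{k=1}^n\chi'(t_k)^{-1}\ell_{j'}(t_0t_k\varphi')=c'^{\,e_0}\chi'(t_0)P(\chi')\pmod p.
\]
The factor $c'^{\,e_0}\chi'(t_0)$ is a unit, and the theorem follows.
\end{proof}

\subsection{Prime divisors of the periods}

We first bound the height of $P(\chi)$. The next lemma avoids any use of integral models at bad primes.

\begin{lem}\label{lem:der}
Let $\mathcal K$ be a field of characteristic $0$ containing all roots of unity, and let $\mathcal L/\mathcal K$ be a Galois extension of degree $n$. Let $|\cdot|$ be a non-archimedean absolute value on $\mathcal L$, and let $\partial$ be a derivation of $\mathcal K$ with $|\partial b|\leq C|b|$ for all $b\in\mathcal K$. Then $|\partial b|\leq C|n|^{-2}|b|$ for all $b\in\mathcal L$.
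\end{lem}

\begin{proof}
We may complete both fields, which replaces $n$ by a divisor. The maximal unramified subextension has an orthonormal basis formed by powers of an element $a$, whose minimal polynomial $Q$ is integral with $|Q'(a)|=1$. Differentiating $Q(a)=0$ gives $|\partial a|\leq C$, so the bound is unchanged on this subextension.

The inertia group is solvable, so what remains is a tower of Kummer extensions of prime degree. Consider one step $\mathcal K(a)$, of degree $q$, with $a^q\in\mathcal K$. Write $b=\sum_{i<q}b_ia^i$. Averaging over the Galois group gives $|b_ia^i|\leq|q|^{-1}|b|$. Also $|\partial a/a|=|q|^{-1}|\partial(a^q)/a^q|\leq|q|^{-1}C$. So the step multiplies the bound by at most $|q|^{-2}$.
\end{proof}

\begin{prop}\label{prop:height}
Let $j\neq0$. There are numbers $\beta_v\geq0$, indexed by the places $v$ of $\Q$, with
\[
\sum_v\beta_v\ll|j|\log(2|j|\Nm\fc),
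\]
such that $|P(\chi)|\leq e^{\beta_v}$ for all $\chi\in\fX_j(\fc)$ and all absolute values of $\Qbar$ extending $|\cdot|_v$.
\end{prop}

\begin{proof}
Let $\Omega$ be a fixed finite union of cosets of $T^\circ$ mapping onto $T(F)\backslash\hT$. Each $P(\chi)$ is an average of $h_0[T_S^\circ:V_S]m(\fc)$ terms $\chi(t)^{-1}\ell_j(tg_\ff\varphi^\circ)$ with $t\in\Omega$. Here $\chi(t)$ is a root of unity times the $j$-th power of one of finitely many algebraic numbers. So it suffices to prove such a bound for $\ell_j(\varphi)$, uniformly in $\varphi=tg_\ff\varphi^\circ$.

Take $U'$ as in \eqref{eq:level}, of index $n=O(\Nm\fc^3)$. There are two maps $\Sh_{U'}\to\Sh_U$, both \'etale outside the cusps. The first is the Galois projection. The second is defined by $tg_\ff$, and $\varphi$ is the pullback of $\varphi^\circ$ by it. Put $\partial=d/du$ and $\Psi=\varphi/du$. Below, $C_v\geq1$ denotes a constant independent of $\fc$, $t$ and $j$, equal to $1$ for all but finitely many $v$.

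Let $v$ be finite, and extend scalars to $\bC_v$. The function $u$ identifies a neighborhood of the image of $x^\pm$ in $\Sh_U$, free of cusps, with an open disc of radius $r_v$. We can take $r_v=1$ for all but finitely many $v$. For $r<r_v$ in the value group, the Gauss norm of radius $r$ on the function field satisfies $|\partial b|\leq r^{-1}|b|$. Extend it in any way to the function field of the component of $\Sh_{U'}$ through $x^\pm$. By Lemma~\ref{lem:der}, $\partial$ has norm at most $r^{-1}|n|^{-2}$ there.

Fix a projective embedding of $\Sh_U$. On each standard affine chart write $\varphi^\circ=\sum a_i\,db_i$, with $a_i,b_i$ polynomials in the affine coordinates. On one of the charts, the pullbacks of these coordinates by the second map have norm at most $1$. It follows that
\[
|\partial^{e-1}\Psi|\leq C_v\bigl(r^{-1}|n|^{-2}\bigr)^e\qquad(e\geq1).
\]
The function $\partial^{e-1}\Psi$ is regular above the closed disc of radius $r$, and the bound holds for every extension of the Gauss norm. By the maximum principle it holds for the value at $x^\pm$. Letting $r\to r_v$ gives
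\[
|\partial^{e-1}\Psi(x^\pm)|\leq\bigl(C_v|n|^{-2}\bigr)^e.
\]
By Lemma~\ref{lem:ode}(1), the $e$-th derivative of $u$ with respect to $w$ at $0$ has absolute value at most $C_v^e$. The chain rule now yields
\[
|\ell_j(\varphi)|\leq\bigl|\,|j|!\,\bigr|^{-1}\bigl(C_v|n|^{-2}\bigr)^{|j|}.
\]

Let $v$ be archimedean. Both maps are local isometries for the hyperbolic metrics, and $\varphi^\circ$ is bounded for this metric. Hence $\Psi$ is uniformly bounded on a fixed disc in the variable $u$. Every conjugate of the series $u(w)$ converges near $0$, by Lemma~\ref{lem:ode}(1) and Cauchy's existence theorem. Cauchy's inequality gives $|\ell_j(\varphi)|\leq C_v^{|j|}$.

Taking logarithms and summing over $v$ gives $O(|j|\log(2|j|n))$, as required.
\end{proof}

For $\pp$ good for $\fc$ and $0<|j|<p$, put
\[
\mathcal N(\fc,j,\pp)=\max_{\PP\mid\pp}\ \#\bigl\{\chi\in\fX_j(\fc):P(\chi)\neq0,\ P(\chi)\equiv0\ (\mathrm{mod}\ \PP)\bigr\}.
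\]

\begin{prop}\label{prop:count}
For all $\fc$ and $j\neq0$,
\[
\sum_{\pp}\mathcal N(\fc,j,\pp)\ll m(\fc)\,|j|\log(2|j|\Nm\fc),
\]
where $\pp$ runs over the primes good for $\fc$ with $p>|j|$.
\end{prop}

\begin{proof}
Let $\sigma\in\Gal(\Qbar/K_0)$. The point $\sigma x^\pm$ lies in $x^\pm\hT$ and has the same image in $\Sh_U$ as $x^\pm$. So $\sigma x^\pm=x^\pm t_\sigma$ with $t_\sigma\in\hT\cap U$. The coordinate $w_\pm$ and all translates $\varphi$ of $\varphi^\circ$ are defined over $K_0$, so $\sigma(\ell_j(\varphi))=\ell_j(t_\sigma\varphi)$. Consequently
\[
\sigma(P(\chi))=\chi^\sigma(t_\sigma)P(\chi^\sigma),
\]
where $\chi^\sigma=\sigma\circ\chi\in\fX_j(\fc)$ and $\chi^\sigma(t_\sigma)$ is a root of unity.

Let $\Pi$ be the product of the nonzero $P(\chi)$ for $\chi\in\fX_j(\fc)$. By the last formula, a power of $\Pi$ lies in $K_0^\times$. By Lemma~\ref{lem:coord}(3), above each $\pp$ in the sum there is a place of $K_0$ at which $|\Pi|\leq p^{-\mathcal N(\fc,j,\pp)}$. At every place above $v$, Proposition~\ref{prop:height} gives $\log|\Pi|\leq h_0m(\fc)\beta_v$. The product formula in $K_0$ completes the proof.
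\end{proof}

\subsection{A nonzero period of small weight}

\begin{lem}\label{lem:test}
Let $\chi\in\fX_j(\fc)$ have conductor $\ff$. Let $\varphi_\chi$ be the projection of $g_\ff\varphi^\circ$ to the subspace on which $T^\circ$ acts by $\chi$. Then $\varphi_\chi$ is nonzero on every connected component of $\Sh(\bC)$.
\end{lem}

\begin{proof}
We first show that $\varphi_\chi\neq0$. This is a local question, settled at $S$ by the choice of $\varphi^\circ$. Let $v^e$ exactly divide $\ff$, with $e\geq1$. The inner product of two translates of the spherical vector of $\pi_v$ is a function $I(d)$ of the distance $d$ between the corresponding vertices of the tree. An element of $T_v^{(i)}\smallsetminus T_v^{(i+1)}$, with $i<e$, moves the vertex $g_{v,e}U_v$ by the distance $2(e-i)$. The character $\chi$ is nontrivial on $T_v^{(e-1)}$. So the squared norm of the local projection is a positive multiple of $I(0)-I(2)$. This is nonzero, since otherwise the spherical vector would be fixed by $\mathrm{SL}_2(F_v)$.

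At any finite level, $\hG$ permutes the components transitively through a finite abelian group, of order $n$ say. The characteristic function of a component is therefore $1/n$ plus a combination of locally constant functions that transform by nontrivial characters $\varepsilon$ of $\hG$. Multiplication by such a function carries $\pi$ to $\pi\otimes\varepsilon$, which is not isomorphic to $\pi$ by \eqref{eq:ncm}. So the restriction of $\varphi_\chi$ to a component, extended by zero, has $\pi$-isotypic part $\varphi_\chi/n\neq0$.
\end{proof}

\begin{thm}\label{thm:seed}
Let $M\geq1$ be such that $\psi^M$ is trivial on $T^\circ$. There is a constant $\kappa=\kappa(M)$ with the following property. For every $\fc$, every $j$, every $\chi\in\fX_j(\fc)$ and either choice of sign, there is an integer $J$ of that sign with
\[
J\equiv j\pmod M,\qquad0<|J|\leq(2\Nm\fc)^\kappa,\qquad P(\chi\psi^{J-j})\neq0.
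\]
\end{thm}

\begin{proof}
We treat the sign $+$. For the other sign, use $x^-$ and invert $\psi$ and $\rho$. For $|r|=1$ let $[r]$ be the rotation $w\mapsto rw$ of the uniformizing disc. Let $t_1=1,t_2,\dots,t_{h_0}$ represent $\hT/T(F)T^\circ$, and put $\nu=\chi\psi^{-j}$. For $J\equiv j\pmod M$ we have
\[
P(\nu\psi^J)=\frac1{h_0}\sum_k\nu\psi^J(t_k)^{-1}\ell_J(t_k\varphi_\chi).
\]
Hence the generating series of these periods is
\begin{equation}\label{eq:gen}
\mathcal F=\sum_{\substack{J\geq1\\J\equiv j\,(M)}}P(\nu\psi^J)w^{J-1}dw=\frac1{h_0M}\sum_{k=1}^{h_0}\sum_{\zeta^M=1}\zeta^{-j}\nu(t_k)^{-1}\bigl[\zeta\psi(t_k)^{-1}\bigr]^*(t_k\varphi_\chi).
\end{equation}
For $\gamma\in T(F)$ we have $[\rho(\gamma)]^*\varphi=\gamma\varphi$ on the disc. So we may collect the rotations according to their classes modulo $\rho(T(F))$, and write
\[
\mathcal F=\sum_{i=1}^a[r_i]^*\varphi_i.
\]
Here $r_1=1,r_2,\dots,r_a$ lie in distinct classes and depend only on $M$. By \eqref{eq:level}, the $\varphi_i\in\pi$ are fixed by an open normal subgroup $U'\subset U$ of index $n=O_M(\Nm\fc^3)$.

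\emph{Step 1: $\varphi_1$ is a positive multiple of $\varphi_\chi$.} Suppose $\psi(t)$ is a root of unity. Write $t^{h_0}\in\gamma T^\circ$ with $\gamma\in T(F)$. Then $\rho(\gamma)$ is a root of unity, so $\gamma\in T^\circ$. As $\hT/T^\circ$ is torsion-free, $t\in T^\circ$. It follows that the terms of \eqref{eq:gen} in the trivial class have $k=1$ and $\zeta=\rho(\gamma)$, with $\gamma\in T(F)\cap T^\circ$. Each of them equals $\rho(\gamma)^{-j}\gamma\varphi_\chi=\varphi_\chi$.

\emph{Step 2: $\mathcal F\neq0$.} Let $\mathcal H\simeq\mathrm{PSL}_2(\mathbf R)$ be the automorphism group of the disc, and let $\Gamma\subset\mathcal H$ be the lattice defined by $U'$. Its commensurator is $G(F)\cap\mathcal H$, and the only rotations in this group come from $T(F)$. So the lattices $\Gamma_i=[r_i]^{-1}\Gamma[r_i]$ are pairwise incommensurable.

By Ratner's theorem \cite{Rat}, the closure of the diagonal $\mathcal H$-orbit in $\prod_i\Gamma_i\backslash\mathcal H$ is a finite volume orbit of a closed connected subgroup containing the diagonal. Such a subgroup is a product of partial diagonals, and two indices in the same block would give commensurable lattices. Hence the diagonal orbit is dense.

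The form $[r_i]^*\varphi_i$ defines a continuous function on $\Gamma_i\backslash\mathcal H$, which transforms by a nontrivial character under rotations. If $\mathcal F=0$, the sum of these functions vanishes on the diagonal orbit, hence on the whole product. Then each function is constant, and so is zero. For $i=1$ this contradicts Step 1 and Lemma~\ref{lem:test}.

\emph{Step 3: the order of vanishing.} For $\mathbf k=(k_i)\in(U/U')^a$ put $\mathcal F_{\mathbf k}=\sum_i[r_i]^*(k_i\varphi_i)/dw\in\bC[[w]]$. Let $\mathcal Q$ be the product of the nonzero $\mathcal F_{\mathbf k}$. By Step 2, $\mathcal F/dw$ divides $\mathcal Q$.

Up to sign, $\mathcal Q$ is a coefficient of the polynomial $\prod_{\mathbf k}(Z-\mathcal F_{\mathbf k})$. So it is a polynomial, of weighted degree at most $n^a$, in the elementary symmetric functions of the $a$ families $\{[r_i]^*(k\varphi_i)/dw\}_{k\in U/U'}$. The elementary symmetric functions of the $k\varphi_i$ are sections of powers of $\Omega^1(\mathrm{cusps})$ on $\Sh_U$. By Lemma~\ref{lem:ode}(2), $\mathcal Q$ is a polynomial of degree $O(n^a)$ in the functions $y_l(r_iw)$.

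By Lemma~\ref{lem:ode}(1), these functions together with $w$ form a nonsingular trajectory of a polynomial vector field on some $\bC^N$. The trajectory and the field depend only on $M$. Gabrielov's theorem \cite{Gab} states that a polynomial of degree $d$ which is not identically zero on such a trajectory vanishes at $w=0$ to order $O(d^{2N})$. Therefore
\[
\ord_{w=0}(\mathcal F/dw)\leq\ord_{w=0}\mathcal Q\ll_M\Nm\fc^{6aN},
\]
which proves the theorem.
\end{proof}

\part{Applications}

\section{Nonvanishing for almost all conductors}

In this section we combine Theorem~\ref{thm:cong}, Proposition~\ref{prop:count} and Theorem~\ref{thm:seed}.

\subsection{Factorization of a typical ideal}

Fix $0<\theta'<1$. For large $X$ put $D=\exp((\log X)^{\theta'})$. Let $\sigma_0$ be the divisor function.

\begin{lem}\label{lem:anatomy}
For every $\delta>0$ there is an integer $M_0\geq1$ with the following property. For every $R\geq2$ there is a finite set $\mathcal E\subset[1,\infty)$ such that, for large $X$, all but a proportion $\delta$ of the ideals $\fc$ of norm at most $X$ can be written as $\fc=\fc_0\pp_1\cdots\pp_r$, where:
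\begin{enumerate}
\item $\Nm\fc_0\leq y$ and $\Nm\pp_i>y^R$ for all $i$, for some $y=D^e$ with $e\in\mathcal E$;
\item each $\pp_i$ is good for $\fc/\pp_i$;
\item $r\geq2$, the primes $\pp_1$ and $\pp_2$ are inert in $K$, and $\gcd(m(\pp_1),m(\pp_2))$ divides $M_0$;
\item $\sum_i\sigma_0(m(\pp_i))\leq(\log X)^3$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\fc$ uniformly at random. An ideal $\mathfrak a$ prime to $S$ divides $\fc$ with probability $\Nm\mathfrak a^{-1}\bigl(1+O((\Nm\mathfrak a/X)^{1/[F:\Q]})\bigr)$ when $\Nm\mathfrak a\leq X$. The sieve estimates used below can be found in \cite[Ch.~6]{IK}.

A prime of degree at least $2$ and norm greater than $D$ divides $\fc$ with probability $O(D^{-1/2})$. Next consider products $\pp\mathfrak q\mid\fc$, where $\pp$ has prime norm $p>D$ and $\mathfrak q$ is a prime with $\Nm\mathfrak q\equiv0,\pm1\pmod p$. Their expected number is $O(\sum_{p>D}p^{-2}\log X)=o(1)$. So, with probability $1-o(1)$, condition (2) holds for all prime factors of norm greater than $D$. The expectation of $\sum_{\pp\mid\fc}\sigma_0(m(\pp))$ is $O((\log X)^2)$, which gives (4) with probability $1-o(1)$.

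For (3), fix $\theta'<\theta''<1$. Let $\mathcal I$ be the set of inert primes of degree one with norm between $\exp((\log X)^{\theta''})$ and $X^{1/4}$. Then $\Lambda=\sum_{\pp\in\mathcal I}1/p\asymp\log\log X$. The number of $\pp\in\mathcal I$ dividing $\fc$ has mean $\Lambda+o(1)$ and variance $O(\Lambda)$. So with probability $1-o(1)$ there are at least $\Lambda^2/3$ pairs of such primes. By the Brun--Titchmarsh inequality, the expected number of pairs for which $\gcd(m(\pp),m(\pp'))>z$ is
\[
\ll\sum_{n>z}\Bigl(\frac{\log\log X}{\#(\Z/n\Z)^\times}\Bigr)^2\ll\frac{\Lambda^2}{z}.
\]
Take $z$ large in terms of $\delta$, and put $M_0=z!$. Then a pair as in (3) exists outside a set of probability $\delta/4$. For large $X$ its members have norm greater than any fixed power of $D$.

For (1), let $b\geq2$, $n=\lceil bR\log(4/\delta)\rceil$ and $D_k=D^{(bR)^k}$. For $0\leq k<n$, consider the event that $\fc$ has no prime factor with norm in $(D_k,D_{k+1}]$. Since $\log D_n=o(\log X)$, the fundamental lemma of the sieve and Mertens' theorem show that these events are asymptotically independent, each of probability $1/bR$. So one of them occurs outside a set of probability $\delta/4+o(1)$.

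Let $\fc_{(k)}$ be the part of $\fc$ supported on primes of norm at most $D_k$. The mean square of $\log\Nm\fc_{(k)}$ is $O((\log D_k)^2)$. Hence $\Nm\fc_{(k)}\leq D_k^b$ for all $k<n$, outside a set of probability $O(n/b^2)$. This is less than $\delta/4$ when $b$ is large. For an index $k$ at which the gap occurs, take $\fc_0=\fc_{(k)}$ and $y=D_k^b$, so that $y^R=D_{k+1}$.
\end{proof}

\subsection{The available changes of weight}

Fix an integer $M_1\geq1$ divisible by $h_0$ times the order of $\psi|_{T^\circ}$. We also require that every $k\in\widehat\Z^\times$ with $k\equiv1\pmod{M_1}$ be a value of the cyclotomic character on $\Gal(\Qbar/K_0)$. The order of $\omega_\PP$ then divides $M_1m(\pp)$.

\begin{lem}\label{lem:exponents}
Let $\pp$ be large, let $m=m(\pp)$, and let $\xi$ be a character of $T_\pp^\circ/T_\pp^{(1)}$ of order $m/d$. There are $b\in\widehat\Z^\times$ and a character $\nu$ of weight $0$, equal to $\xi^{-1}$ on $T_\pp^\circ$, with the following property. For each $a$ in
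\[
\cA(\xi)=\{da':a'\in\Z,\ a'\equiv b\ (\mathrm{mod}\ M_1),\ \gcd(a',m)=1\}
\]
there is a prime $\PP(\xi,a)$ above $\pp$ such that $\lambda_{\PP(\xi,a)}^a=\nu\psi^a$.
\end{lem}

\begin{proof}
Choose $\PP\mid\pp$. Since $\omega_\PP$ is faithful on $T_\pp^\circ/T_\pp^{(1)}$, there is $b\in\widehat\Z^\times$ such that $\xi$ is the restriction of $\omega_\PP^{db}$. Put $\nu=\omega_\PP^{-db}$. Given $a'$, choose $k\in\widehat\Z^\times$ with $ka'\equiv b\pmod{M_1m}$. Then $k\equiv1\pmod{M_1}$, so some $\sigma\in\Gal(\Qbar/K_0)$ raises all roots of unity to the power $k$. As $\sigma$ fixes $\psi$, we have $\omega_{\sigma\PP}=\omega_\PP^k$. Thus $\lambda_{\sigma\PP}^a=\psi^a\omega_\PP^{-kda'}=\nu\psi^a$.
\end{proof}

The point of the lemma is that $\nu$ does not depend on $a$. We fix the choices in it for every $\pp$ and $\xi$.

We shall use Iwaniec's bound for Jacobsthal's function \cite{Iwa} in the following form. If one residue class is excluded modulo each prime dividing $n$, then every interval of length $C(\log2n)^2$ contains an integer that is not excluded. In particular,
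\begin{equation}\label{eq:jac}
\textrm{$\cA(\xi)$ meets every interval of length $O(d(\log p)^2)$.}
\end{equation}

\subsection{Proof of the nonvanishing}

\begin{thm}\label{thm:main}
Fix $j\in\Z$ and $0<\theta<1$. For almost all $\fc$ prime to $S$,
\[
\#\{\chi\in\fX_j(\fc):P(\chi)=0\}\leq m(\fc)\exp\bigl(-(\log\Nm\fc)^\theta\bigr).
\]
\end{thm}

\begin{proof}
Fix $\theta<\theta'<1$ and $\delta>0$. It suffices to show that the exceptional ideals have upper density at most $\delta$. Take $M_0$ from Lemma~\ref{lem:anatomy}, and put
\[
Q=M_0M_1,\qquad M=M_0Q,\qquad\kappa=\kappa(M),\qquad R=6(\kappa+3).
\]
Implied constants may now depend on $j$, $\theta'$ and $\delta$. Let $X$ be large. Fix one of the finitely many values of $y$ in Lemma~\ref{lem:anatomy}, and put $Y=y^{\kappa+3}$. Consider an ideal $\fc=\fc_0\pp_1\cdots\pp_r$ of norm at most $X$ that satisfies conditions (1)--(4) of that lemma for this $y$. Thus $\Nm\pp_i>Y^6$. Put $\fc_i=\fc_0\pp_1\cdots\pp_i$ and $m_i=m(\pp_i)$.

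Let $\Xi$ be the character group of $\prod_{v\mid\fc}T_v^\circ/T_v^{(e_v)}$. It has order $m(\fc)$, and the fibers of the restriction map $\fX_j(\fc)\to\Xi$ have at most $h_0$ elements. For $\xi\in\Xi$, let $\xi_i$ be its component at $\pp_i$ and let $m_i/d_i$ be the order of $\xi_i$.

\emph{Step 1: two small sets of characters.} The proportion of $\xi$ with $d_i>D$ for some $i$ is at most
\begin{equation}\label{eq:small-order}
\sum_i\sum_{d\mid m_i,\,d>D}\frac1d\leq\frac{(\log X)^3}{D}.
\end{equation}

Call $\xi$ \emph{irregular} if there are an index $i$, an exponent $a\in\cA(\xi_i)$ with $|a|\leq2Y$, a weight $0<|j'|\leq Y$, and a character $\chi'\in\fX_{j'}(\fc_{i-1})$ that agrees with $\xi$ at the primes dividing $\fc_{i-1}$, such that
\[
P(\chi')\neq0\qquad\textrm{and}\qquad P(\chi')\equiv0\pmod{\PP(\xi_i,a)}.
\]
Once $\xi_i$, $a$ and $j'$ are given, there are at most $\mathcal N(\fc_{i-1},j',\pp_i)$ possibilities for the component of $\xi$ at $\fc_{i-1}$. So the proportion of irregular $\xi$ is at most
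\[
\Delta(\fc)=5Y\sum_{\fc'\pp\mid\fc}\ \sum_{0<|j'|\leq Y}\frac{\mathcal N(\fc',j',\pp)}{m(\fc')},
\]
where $\pp$ is good for $\fc'$ and has norm greater than $Y^6$. This expression makes sense for every $\fc$. By Proposition~\ref{prop:count},
\[
\sum_{\Nm\fc\leq X}\Delta(\fc)\ll Y\sum_{\Nm\fc'\leq X}\frac{X}{Y^6\,\Nm\fc'}\cdot Y^2\log X\ll\frac{X(\log X)^2}{Y^3}.
\]
After discarding $o(X)$ ideals, we may therefore assume that $\Delta(\fc)\leq1/Y$.

Now let $\chi\in\fX_j(\fc)$ restrict to a character $\xi$ which is not irregular and has $d_i\leq D$ for all $i$. We show that $P(\chi)\neq0$.

\emph{Step 2: a first chain of weights.} Put $j_r=j$. For $i=r,r-1,\dots,1$, use \eqref{eq:jac} to choose $a_i\in\cA(\xi_i)$ so that $j_{i-1}=j_i+a_i$ satisfies
\[
\sgn(j_{i-1})=\eta(\pp_i)\sgn(j_i),\qquad|j_i|+2\leq|j_{i-1}|\leq|j_i|+O(D(\log X)^2).
\]
As $r\leq\log X$, all these weights are $O(D(\log X)^3)$. Let $\nu_i$ be the character attached to $\xi_i$ by Lemma~\ref{lem:exponents}, and put
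\begin{equation}\label{eq:chain}
\chi_r=\chi,\qquad\chi_{i-1}=\chi_i\,\lambda_{\PP(\xi_i,a_i)}^{a_i}=\chi_i\,\nu_i\psi^{a_i}.
\end{equation}
Then $\chi_i\in\fX_{j_i}(\fc_i)$, and $\chi_i$ agrees with $\xi$ at the primes dividing $\fc_i$. By Theorem~\ref{thm:seed} there is $J\equiv j_0\pmod M$, with the sign of $j_0$, such that
\[
0<|J|\leq(2y)^\kappa\qquad\textrm{and}\qquad P(\chi_0\psi^{J-j_0})\neq0.
\]

\emph{Step 3: adjusting the last two links.} For $i=1,2$ write $a_i=d_ia_i'$. We replace $a_i'$ by $a_i'+Qx_i$, where
\[
d_1x_1+d_2x_2=(J-j_0)/Q.
\]
The right side is divisible by $M_0$, hence by $d=\gcd(d_1,d_2)$. So the integer solutions exist and have the form
\[
(x_1,x_2)=(x_1^0+sd_2/d,\ x_2^0-sd_1/d),\qquad s\in\Z.
\]
We need $a_i'+Qx_i$ to be prime to $m_i$. At primes dividing $Q$ this holds automatically. A prime $q\mid m_1$ with $q\nmid Q$ does not divide $m_2$, by Lemma~\ref{lem:anatomy}(3), and so does not divide $d_2$. It therefore excludes exactly one class of $s$ modulo $q$. The same is true with the indices interchanged.

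By Iwaniec's bound, the values of the new weight $j_1=j_2+a_2$ that remain available meet every interval of length $O(D^2(\log X)^2)$. Choose one of sign $-\sgn(j_2)$ with
\[
|j_2|+2\leq|j_1|\ll D^2(\log X)^3.
\]
Redefine $\chi_1$ and $\chi_0$ by \eqref{eq:chain}. The characters $\nu_i$ have not changed, and $a_1+a_2$ has increased by $J-j_0$. So the new $\chi_0$ is the character of weight $J$ found in Step 2, and $P(\chi_0)\neq0$. From now on $j_0=J$.

\emph{Step 4: conclusion.} For large $X$, all weights in the chain have absolute value at most $Y$. Each pair $(j_i,j_{i-1})$ is admissible for $\pp_i$. For $i\geq2$ this holds by construction. For $i=1$ it holds because $\pp_1$ is inert, $j_1\neq0$, and $\sgn(j_0)=\sgn(j_2)=-\sgn(j_1)$.

Suppose that $P(\chi_{i-1})\neq0$. Since $\xi$ is not irregular, $P(\chi_{i-1})$ is a unit at $\PP(\xi_i,a_i)$. Theorem~\ref{thm:cong} then gives $P(\chi_i)\neq0$. By induction, $P(\chi)\neq0$.

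By Step 1, the number of $\chi\in\fX_j(\fc)$ with $P(\chi)=0$ is thus at most
\[
h_0m(\fc)\bigl((\log X)^3/D+1/Y\bigr).
\]
For large $X$ this is less than $m(\fc)\exp(-(\log X)^\theta)$, and $\Nm\fc\leq X$.
\end{proof}

\section{Arithmetic consequences}\label{sec:arith}

We now let $\xi_S$ vary, and we allow $\fc$ to be any nonzero ideal of $\cO_F$. For each indefinite $\xi_S$ we fix the choices of \S2.2, so that $P(\chi)$ is defined whenever $\chi|_{T_S^\circ}$ is indefinite.

\subsection{On the Bloch--Kato conjecture}

\begin{thm}\label{thm:BK}
Assume \eqref{eq:ncm}, and fix $j\in\Z$ and $0<\theta<1$. For almost all $\fc$, the following hold for all characters $\chi$ of weight $j$ that are trivial on $\widehat\cO_\fc^\times$, with at most $h(\fc)\exp(-(\log\Nm\fc)^\theta)$ exceptions.
\begin{enumerate}
\item If $j=0$ and $\epsilon(f,\chi)=-1$, then $P(\chi)\neq0$, and at every finite place of the coefficient field
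\[
\ord_{s=1}L(f/K,\chi,s)=\dim\Sel(K,V_{f,\chi})=1.
\]
\item If $j\neq0$ and $\epsilon(f,\chi)=+1$, then $L(f/K,\chi,1)\neq0$.
\end{enumerate}
\end{thm}

\begin{proof}
By \S\ref{subsubsec:root}, in both cases the condition on the root number says that $\chi|_{T_S^\circ}$ is indefinite. Write $\fc=\fc_S\fc'$, with $\fc_S$ supported on $S$ and $\fc'$ prime to $S$. The ideals with $\Nm\fc_S>z$ have upper density tending to $0$ as $z\to\infty$, so we may fix $\fc_S$. Then only finitely many $\xi_S$ occur, and $h(\fc)\gg m(\fc')$. Apply Theorem~\ref{thm:main} to each indefinite $\xi_S$, with an exponent between $\theta$ and $1$. This gives $P(\chi)\neq0$ outside a set of the stated size.

Theorem~\ref{thm:known} now gives (2) and the order of vanishing in (1). It also gives the dimension in (1). Indeed, the Bloch--Kato local conditions for an abelian variety are the Kummer conditions, the $\chi$-part of the Mordell--Weil group has rank one, and the $\chi$-part of $\Sha$ is finite.
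\end{proof}

\subsection{On Mordell--Weil ranks}

\begin{lem}\label{lem:descent}
Let $E/F$ be an elliptic curve, and let $L$ be a subextension of $K[\fc]/K$. Then
\[
\rank_\Z E(L)\ll[L:K]\log(2\Nm\fc).
\]
\end{lem}

\begin{proof}
Put $L'=L(E[2])$, and let $d'$ be its absolute discriminant. The conductor-discriminant formula gives $\log|d'|\ll[L:K]\log(2\Nm\fc)$. By Minkowski's bound, the class number $h'$ of $L'$ is at most the number of ideals of norm at most $|d'|^{1/2}$. Hence $h'\leq|d'|\,\zeta(2)^{[L':\Q]}$. Let $S'$ be the set of places of $L'$ that are archimedean, divide $2$, or lie above a prime of bad reduction of $E$. Then $\#S'\ll[L:K]$, and a $2$-descent gives $\rank_\Z E(L')\leq2(\#S'+\log_2h')$.
\end{proof}

\begin{thm}\label{thm:MW}
Let $E/F$ be a modular elliptic curve satisfying \eqref{eq:ncm} and \eqref{eq:ind}, and let $0<\theta<1$. For almost all $\fc$ prime to $\fN$, all but at most $h(\fc)\exp(-(\log\Nm\fc)^\theta)$ characters $\chi$ of $\mathcal G_\fc$ satisfy
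\[
\ord_{s=1}L(E/K,\chi,s)=\dim_\bC(E(K[\fc])\otimes\bC)^\chi=1,
\]
with this line spanned by a Heegner point and with the $\chi$-part of $\Sha(E/K_\chi)$ finite. Moreover,
\[
\bigl|\rank_\Z E(K[\fc])-h(\fc)\bigr|\leq h(\fc)\exp\bigl(-(\log\Nm\fc)^\theta\bigr).
\]
\end{thm}

\begin{proof}
By \eqref{eq:ind}, a nonsplit prime $v\mid\fN$ is inert, and every character $\chi$ of $\mathcal G_\fc$ is trivial on $T_v$. So $\Sigma(\chi)=\Sigma(1)$ and $\epsilon(f,\chi)=-1$. By Faltings' isogeny theorem, $A$ is isogenous to $E$. Fix $\theta<\theta_1<1$. Theorems~\ref{thm:BK} and~\ref{thm:known} give the first assertion with $\theta_1$ in place of $\theta$.

Let $Z$ be the set of characters whose multiplicity in $E(K[\fc])\otimes\bC$ is not $1$. Then $\#Z\leq h(\fc)\exp(-(\log\Nm\fc)^{\theta_1})$, and $Z$ is stable under $\Gal(\Qbar/\Q)$. The orbit of a character $\chi$ of order $n$ has $\#(\Z/n\Z)^\times\gg n/\log(2\Nm\fc)$ elements. It contributes at most $\rank_\Z E(K_\chi)$ to the rank, and by Lemma~\ref{lem:descent} this is $O(n\log(2\Nm\fc))$. Summing over the orbits in $Z$ gives
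\[
\bigl|\rank_\Z E(K[\fc])-h(\fc)\bigr|\ll\#Z\cdot(\log2\Nm\fc)^2.
\]
Since $\theta_1>\theta$, this is within the stated bound once $\Nm\fc$ is large.
\end{proof}

\end{document}
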